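\documentclass{amsart}

\usepackage{amssymb,enumerate}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{teo}{Main Theorem}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Cl}{\mathcal{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}

\begin{document}

\title{On polygons and colors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct thick generalized polygons with finitely many points on each
line and infinitely many lines through each point, which answers a
question of Tits. Examples are obtained in every even gonality at least
four. In particular, there is an infinite generalized quadrangle with ten
points on each line.
\end{abstract}

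\maketitle

\section{Introduction}

Tits asked whether a thick generalized polygon can have finite lines and
yet be infinite. Recall that a \emph{generalized $N$-gon} \cite{Ti59} is a
geometry of points and lines whose incidence graph has diameter $N$ and
girth $2N$. It is \emph{thick} if all valencies are at least $3$. A thick
polygon has an \emph{order} $(s,t)$: each line has $s+1$ points and each
point lies on $t+1$ lines. Moreover, $s=t$ if $N$ is odd
\cite[Section 1.5]{VM98}. The question is therefore whether there is a
generalized $2n$-gon with $2\leq s<\infty$ and $t$ infinite. Such polygons
are called \emph{semifinite} or \emph{locally finite}, and their existence
is one of the problems listed in \cite[Appendix E]{VM98}.

The earlier results known to us are all negative. Semifinite quadrangles
were ruled out for $s=2$ by Cameron \cite{Ca81}, for $s=3$ by Brouwer
\cite{Br91} and Kantor (unpublished), and for $s=4$ by Cherlin \cite{Ch05},
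who used indiscernible sequences. Bishnoi and De Bruyn \cite{BD16,BD17}
showed for $s\leq4$ that a semifinite hexagon cannot contain one of the
known hexagons of order $(s,s)$ as a full subgeometry. In contrast,
polygons with both parameters infinite are plentiful. Tits \cite{Ti77}
obtained them by free completion, and Baldwin \cite{Ba94} and Tent
\cite{Te00} produced examples of finite Morley rank with Hrushovski's
amalgamation method \cite{Hr93}.

Our aim is to answer Tits' question affirmatively. The plan resembles
the construction of colored fields, due to Poizat \cite{Po99}, in the
form given to it by Baudisch, Martin-Pizarro and Ziegler \cite{BMZ06}.
There one works with colored partial structures, imposes finite bounds on
the number of realizations of certain extensions, and analyzes when a
minimal extension of predimension zero respects these bounds. The
structure sought is a limit in which every permitted extension has been
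made. Here the bound is the number of points on a line, and the minimal
extensions are the paths of Tits' free completion. These paths cannot be
added blindly, because a full line may end up with no point at which to
attach the next one. We therefore color \emph{pairs} of points, painting a
pair black if it is destined not to be opposite. The work lies in
extending the coloring to each new path. This one-step extension property
is all we need; neither codes nor full amalgamation will be used.

Throughout, $n\geq2$ and $s\geq2$ are integers and $m=n-1$.

\begin{teo}
Suppose that
\[
s\geq 9\ \text{ if } n=2,\qquad s\geq4\ \text{ if } n\in\{3,4\},\qquad
s\geq3\ \text{ if } n\geq5 .
\]
Then for every infinite cardinal $t$ there is a generalized $2n$-gon of
order $(s,t)$. If $t$ is uncountable, there are $2^t$ pairwise
non-isomorphic ones.
\end{teo}

Section \ref{S:bridges} introduces the minimal extensions, which we call
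bridges. In Section \ref{S:black} we define the colorings and reduce their
extension to a combinatorial problem. It is solved for quadrangles in
Section \ref{S:labels}, by means of a sum-free set and Hall's marriage
theorem, and for the other polygons in Section \ref{S:long}. These two
sections are independent of each other. In the last section we pass to the
limit and list the values of $s$ which remain undecided.

\section{Bridges}\label{S:bridges}

A \emph{geometry} $\Gamma$ is a set of points together with a family of
subsets of size $s+1$, called lines. We write $\Gamma$ also for the set of
points. For points $x$ and $y$, let $d(x,y)\in\N\cup\{\infty\}$ be half
their distance in the incidence graph. For a line $L$, put
$d(x,L)=\min_{y\in L}d(x,y)$. The geometry is \emph{admissible} if its
incidence graph has no circuit of length less than $4n$.

\begin{lemma}\label{L:nearest}
If $\Gamma$ is admissible and $d(x,L)=k\leq m$, then exactly one point of
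$L$ has distance $k$ from $x$.
\end{lemma}
\begin{proof}
Two such points give two geodesics of length $2k+1$ from $x$ to $L$ in the
incidence graph, and hence a circuit of length at most $4k+2<4n$.
\end{proof}

\begin{definition}\label{D:bridge}
Let $p$ and $q$ be points of an admissible geometry $\Gamma$ with
$d(p,q)\geq m+2$. Put $x_0=p$ and $x_m=q$. Take new points
$x_1,\dotsc,x_{m-1}$, and disjoint sets $Z_1,\dotsc,Z_m$ of $s-1$ further
new points each. The geometry $\Gamma'$ obtained by adding these points
and the lines
\[
\ell_i=\{x_{i-1},x_i\}\cup Z_i\qquad(1\leq i\leq m)
\]
arises from $\Gamma$ by a \emph{bridge} from $p$ to $q$. We call
$x_1,\dotsc,x_{m-1}$ the \emph{joints} of the bridge. The points $x_{i-1}$
and $x_i$ are the \emph{ends} of $\ell_i$, and the elements of $Z_i$ are
its \emph{inner points}.
\end{definition}

This notation will be kept whenever a bridge is being added. The points
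and lines of $\Gamma$ are then called \emph{old}, and $d'$ denotes the
distance in $\Gamma'$. For $y\in\Gamma$ and $z\in Z_i$ we have
\begin{align*}
d'(x_i,y)&=\min\{\,i+d(p,y),\ m-i+d(q,y)\,\},\\
d'(z,y)&=1+d'(y,\ell_i)=1+\min\{\,d'(x_{i-1},y),\ d'(x_i,y)\,\}.
\end{align*}
For $0\leq i\leq m$ and $1\leq i\leq m$ respectively, we set
\begin{align*}
D_i&=\{y\in\Gamma : d'(x_i,y)\leq m\}
    =\{y : d(p,y)\leq m-i\ \text{ or }\ d(q,y)\leq i\},\\
E_i&=\{y\in\Gamma : d'(y,\ell_i)\leq m-1\}
    =\{y : d(p,y)\leq m-i\ \text{ or }\ d(q,y)\leq i-1\}.
\end{align*}
Thus $E_i$ consists of the old points within distance $m$ of any given
$z\in Z_i$.

\begin{lemma}\label{L:bridge}\mbox{}
\begin{enumerate}[\upshape(a)]
\item $\Gamma'$ is admissible.
\item If $y,y'\in\Gamma$ and $d'(y,y')\leq m<d(y,y')$, then
$\{y,y'\}=\{p,q\}$.
\item $D_{i-1}\cap D_i=E_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
In $\Gamma'$, a new inner point lies on one line and a new joint on two.
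So a circuit, or a geodesic between old points, which uses one new line
uses all of them. This gives (b). It also shows that a new circuit has
length at least $2(m+d(p,q))\geq4n$, which is (a). A point $y$ of
$(D_{i-1}\cap D_i)\setminus E_i$ would satisfy $d(p,y)\leq m-i+1$ and
$d(q,y)\leq i$, contradicting $d(p,q)\geq m+2$. The inclusion
$E_i\subset D_{i-1}\cap D_i$ is clear.
\end{proof}

\begin{remark}
For a finite geometry with $v$ points and $b$ lines, consider the
predimension $\delta=mv-(ms-1)b$. A bridge adds $ms-1$ points and $m$
lines, so it leaves $\delta$ unchanged, while adding a non-empty proper
part of it increases $\delta$. In the language of \cite{BMZ06}, a bridge
is a minimal self-sufficient extension of predimension zero.
Admissibility allows it at most one realization over $p$ and $q$. The
colors will tell us which pairs get one.
\end{remark}

\section{Black pairs}\label{S:black}

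In a generalized $2n$-gon, the points within distance $m$ of a given point
meet each line either completely or in exactly one point. We require the
same of the black partners of a point in a partial geometry.

\begin{definition}\label{D:colored}
A \emph{colored geometry} is an admissible geometry in which some
unordered pairs of points are painted \emph{black}, subject to the
following conditions. Here $B(x)$ is the set of all $y$ such that the pair
$x,y$ is black.
\begin{enumerate}[(C1)]
\item If $d(x,y)\leq m$, then $y\in B(x)$. In particular $x\in B(x)$.
\item If $d(x,L)\geq m$, then $L$ has exactly one point in $B(x)$.
\end{enumerate}
A black pair $p,q$ is \emph{open} if $d(p,q)>m$.
\end{definition}

\begin{lemma}
If $p,q$ is open, then $d(p,q)\geq m+2$.
\end{lemma}
\begin{proof}
Otherwise $d(p,q)=m+1$, and some line $L$ through $q$ contains a point $y$
with $d(p,y)=m$. Then $d(p,L)=m$, and both $y$ and $q$ lie in $B(p)$,
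contrary to (C2).
\end{proof}

So a bridge can be built over any open pair. Fix such a pair $p,q$ in a
colored geometry $\Gamma$, and put $B_0=B(p)$ and $B_m=B(q)$. We look for
subsets $B_1,\dotsc,B_{m-1}$ of $\Gamma$, which are to be the old black
partners of the joints, such that the following holds:
\begin{enumerate}[(B1)]
\item $D_i\subset B_i$ for $0\leq i\leq m$.
\item Every old line $L$ with $d'(x_i,L)\geq m$ has exactly one point in
$B_i$, for $0\leq i\leq m$.
\item $B_{i-1}\cap B_i=E_i$ for $1\leq i\leq m$.
\end{enumerate}
For $i=0$ and $i=m$, conditions (B1) and (B2) follow from (C1) and (C2).
Given such sets, we write
\[
R_i=\Gamma\setminus(B_{i-1}\cup B_i).
\]

\begin{lemma}\label{L:count}
Assume \textup{(B1)--(B3)} and let $L$ be an old line. If $L$ meets $E_i$,
then $L\cap R_i=\emptyset$. Otherwise $|L\cap R_i|=s-1$.
\end{lemma}
\begin{proof}
If $L$ meets $E_i$, one of its points is within distance $m-1$ of
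$x_{i-1}$ or of $x_i$. Then $L$ is contained in $D_{i-1}$ or in $D_i$.
Otherwise $L$ has distance at least $m$ from both $x_{i-1}$ and $x_i$. By
(B2) it has exactly one point in each of $B_{i-1}$ and $B_i$, and these
differ by (B3).
\end{proof}

\begin{lemma}\label{L:extend}
Assume \textup{(B1)--(B3)}, and suppose that there are maps
$c_i\colon R_i\to Z_i$, for $1\leq i\leq m$, which are injective on
$L\cap R_i$ for every old line $L$. Keep the colors of the old pairs, paint
black all pairs of points of $\ell_1\cup\dotsb\cup\ell_m$, and let the old
black partners of the new points be
\[
B_i\ \text{ for the joint } x_i,\qquad
E_i\cup c_i^{-1}(z)\ \text{ for } z\in Z_i .
\]
Then $\Gamma'$ is a colored geometry.
\end{lemma}
\begin{proof}
The prescriptions are compatible, since $p$ and $q$ belong to all $E_i$
and all $B_i$. Condition (C1) holds for old pairs by Lemma
\ref{L:bridge}(b). For a new and an old point it holds by (B1) and the
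description of $E_i$, and for two new points it holds by definition.

We check (C2) for a point and a line at distance at least $m$ in
$\Gamma'$. They cannot both be new. If both are old, their distance in
$\Gamma$ is at least $m$ as well, and nothing has changed.

Consider an old point $y$ and the line $\ell_i$. Then $y\notin E_i$, so by
(B3) it lies in exactly one of $B_{i-1}$, $B_i$ and $R_i$. Accordingly its
only black partner on $\ell_i$ is $x_{i-1}$, $x_i$ or $c_i(y)$.

For a joint and an old line, the condition is (B2).

Finally, consider $z\in Z_i$ and an old line $L$. If $L$ meets $E_i$, then
$d'(z,L)=m$. So $L$ has exactly one point in $E_i$ by Lemma
\ref{L:nearest}, and none in $R_i$ by Lemma \ref{L:count}. If $L$ does not
meet $E_i$, then $c_i$ maps the $s-1$ points of $L\cap R_i$ bijectively
onto $Z_i$. In both cases $z$ has exactly one black partner on $L$.
\end{proof}

To find the sets $B_i$ and the maps $c_i$, we have to know how $\Gamma$
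was built. Let $\Gamma_0$ be the geometry with points $a_k$ and $b_k$, for
$k\in\N$, and no lines. Apart from the trivial pairs $x,x$, its black
pairs are the pairs $a_j,b_k$ with $j\leq k$. This is a colored geometry,
whose points we call \emph{initial}.

\begin{definition}
The class $\Cl$ consists of the colored geometries obtained from
$\Gamma_0$ by finitely many steps, each of which adds a bridge over an
open pair and extends the coloring.
\end{definition}

A member of $\Cl$ is always taken together with such a sequence of steps.
Each of its points is initial, or a joint of exactly one bridge, or an
inner point of exactly one line. When the lines are listed in the order of
their creation, the inner points of a line lie on no earlier line.

\section{Sum-free labels}\label{S:labels}

In this section $n=2$ and $s\geq9$. A bridge is now a single line, there
are no joints, and the open pairs are the black pairs of distinct
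non-collinear points. The difficulty is that both ends of an old line
receive their values under $c_1$ before the line is looked at, and these
values must differ. We make this automatic by attaching labels to the
points.

Let $C=\Z/(s-1)\Z$ and $A=\{3,4,5\}\subset C$. Since $|C|\geq8$, none of
$6,\dotsc,10$ is congruent to an element of $A$. Thus $A$ is sum-free:
\begin{equation}\label{E:sumfree}
(A+A)\cap A=\emptyset .
\end{equation}
(For $|C|=8$ this is the familiar middle third of a cyclic group.)

\begin{lemma}\label{L:hall}
If $U,W\subset C$ and $|U|=|W|\geq|C|-2$, there is a bijection
$f\colon U\to W$ with $f(u)-u\in A$ for all $u\in U$.
\end{lemma}
\begin{proof}
Adding $\{0,1\}$ to a non-empty proper subset of $C$ enlarges it. Hence,
for non-empty $S\subset U$, either $S+A=C$ or $|S+A|\geq|S|+2$. In both
cases $|(S+A)\cap W|\geq|S|$, and Hall's marriage theorem applies.
\end{proof}

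\begin{definition}
A \emph{labeling} of $\Gamma\in\Cl$ consists of a linear order $<$ on the
points and a map $\tau\colon\Gamma\to C$ such that:
\begin{enumerate}[(L1)]
\item $\tau$ maps the inner points of each line bijectively onto $C$.
\item If $y<y'$ form an open pair, or are the two ends of a line, then
$\tau(y')-\tau(y)\in A$.
\end{enumerate}
\end{definition}

We label $\Gamma_0$ by $\tau(a_k)=0$ and $\tau(b_k)=3$, using any linear
order in which all the $a_j$ precede all the $b_k$.

\begin{proposition}\label{P:quadrangle}
Let $\Gamma\in\Cl$ be labeled and let $p,q$ be an open pair. Then the
coloring and the labeling extend to $\Gamma'$.
\end{proposition}
\begin{proof}
Here $E_1=\{p,q\}$, so (B3) says that $p$ and $q$ have no other common
black partner. Suppose that $y$ is one. If $y$ and $p$ lie on a line, then
$q$ is not on this line and has two black partners on it, contrary to
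(C2). For the same reason $y$ is not collinear with $q$. So any two of
$p,q,y$ form an open pair. List the three points as $y_1<y_2<y_3$. By
(L2),
\[
\tau(y_3)-\tau(y_1)=\bigl(\tau(y_3)-\tau(y_2)\bigr)
+\bigl(\tau(y_2)-\tau(y_1)\bigr)
\]
lies in $A\cap(A+A)$, contradicting \eqref{E:sumfree}. Thus (B1)--(B3)
hold.

Write $R=R_1$. We define $c\colon R\to C$, injective on each old line,
such that
\begin{equation}\label{E:c}
c(y)-\tau(y)\in A\qquad\text{for all } y\in R .
\end{equation}
For initial points of $R$, put $c(y)=\tau(y)+3$. Now go through the old
lines $L$ in the order of their creation. If $L\cap R$ is empty, there is
nothing to do. Otherwise $|L\cap R|=|C|$ by Lemma \ref{L:count}. Let
$k\leq2$ be the number of ends of $L$ in $R$. The map $c$ is already
defined on these ends, and not yet on any inner point of $L$.

If both ends $u<v$ are in $R$, then $c(u)\neq c(v)$. Indeed, otherwise
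\[
c(u)-\tau(u)=\bigl(c(v)-\tau(v)\bigr)+\bigl(\tau(v)-\tau(u)\bigr)
\]
would lie in $A\cap(A+A)$, by \eqref{E:c} and (L2). Hence the set $W$ of
values which $c$ does not take on the ends of $L$ has $|C|-k$ elements. By
(L1), so has the set $U$ of labels of the inner points of $L$ which lie in
$R$. Take $f\colon U\to W$ as in Lemma \ref{L:hall}, and put
$c(y)=f(\tau(y))$ for these inner points. This completes the definition of
$c$.

Extend $\tau$ by a bijection $Z_1\to C$, and extend $<$ so that the new
points come after all the old ones. For $y\in R$, let $c_1(y)$ be the
point of $Z_1$ with label $c(y)$. Lemma \ref{L:extend} now turns $\Gamma'$
into a colored geometry. Its open pairs are either open in $\Gamma$ or of
the form $y<c_1(y)$, and the latter satisfy (L2) by \eqref{E:c}. The ends
of the new line satisfy (L2) because they were an open pair in $\Gamma$.
\end{proof}

\section{Long bridges}\label{S:long}

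We now assume $m\geq2$. Labels are no longer needed, since every line has
a joint of its own bridge as an end. Fix $\Gamma\in\Cl$ and an open pair
$p,q$. The points which $B_i$ is forced to contain form the set $F_i$,
where
\[
F_0=B(p),\qquad F_m=B(q),\qquad F_i=D_i\quad(0<i<m).
\]
Note that $D_i\subset F_i$ for all $i$. Exchanging $p$ with $q$ and $i$
with $m-i$ is a symmetry of the situation.

\begin{lemma}\label{L:forced}
Let $L$ be an old line.
\begin{enumerate}[\upshape(a)]
\item $F_{i-1}\cap F_i=E_i$ for $1\leq i\leq m$.
\item If $d'(x_i,L)\geq m$, then $L$ has at most one point in $F_i$.
\item If $0<i<m$ and $L$ meets $F_i$, then $L\subset F_{i-1}\cup F_{i+1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $1<i<m$, part (a) is Lemma \ref{L:bridge}(c). By symmetry it remains
to treat $i=1$. A point $y\in D_1\setminus E_1$ lies on a line through $q$
and differs from $q$. This line has distance more than $m$ from $p$, so
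$q$ is its only point in $B(p)$. Thus $y\notin F_0$.

Part (b) is (C2) for $i\in\{0,m\}$, and follows from Lemma
\ref{L:nearest} otherwise. In (c), every $y\in L$ satisfies
$d'(x_i,y)\leq m+1$, and hence lies in $D_{i-1}\cup D_{i+1}$.
\end{proof}

For $0<i<m$, we say that $y\in\Gamma$ is \emph{free at $i$} if
$y\notin F_{i-1}\cup F_i\cup F_{i+1}$. By (c), no line through such a
point meets $F_i$. We will put $B_i=F_i\cup T_i$, where
$T_0=T_m=\emptyset$ and the sets $T_1,\dotsc,T_{m-1}$ satisfy:
\begin{enumerate}[(T1)]
\item If $y\in T_i$, then $y$ is free at $i$ and
$y\notin T_{i-1}\cup T_{i+1}$.
\item Every old line which misses $F_i$ has exactly one point in $T_i$.
\end{enumerate}
Then (B1) is clear, (B2) follows from (T2) and parts (b) and (c) of the
lemma, and (B3) follows from (T1) and part (a).

Let us spell out (T2) for an old line $L$. The sets $F_0$ and $F_m$ meet
every line. So the indices $i$ for which $L$ misses $F_i$ form the
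interval
\[
I(L)=\{i : a<i<b\},\quad\text{where }\
a=\max\{0,m-d(p,L)\},\ \ b=\min\{m,d(q,L)\}.
\]
Suppose that $I(L)$ is not empty. Then $L$ meets $F_a$ and $F_b$, and it
has distance at least $m$ from $x_a$ and from $x_b$. By (b), it has
exactly one point $w_a$ in $F_a$ and exactly one point $w_b$ in $F_b$.
Choosing the points $w_i\in L\cap T_i$ in accordance with (T1) thus amounts
to choosing a sequence
\begin{equation}\label{E:walk}
w_a,\ w_{a+1},\ \dotsc,\ w_b
\end{equation}
of points of $L$ in which consecutive terms differ.

If a line has at least three inner points, these will suffice. If it has
only two, there is a parity obstruction, which the next lemma removes with
the help of the joints. The reader interested only in $s\geq4$ may skip
it.

\begin{lemma}\label{L:marks}
Let $m\geq4$. Consider one of the bridges of $\Gamma$, with lines
$L_1,\dotsc,L_m$, where $L_j$ has ends $y_{j-1}$ and $y_j$. Suppose that
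it has been decided, in accordance with \textup{(T1)}, to which $T_i$ the
points $y_0$ and $y_m$ belong. Then this can be decided for the joints
$y_1,\dotsc,y_{m-1}$ in such a way that \textup{(T1)} holds, no $T_i$
contains both ends of any $L_j$, and:
\begin{enumerate}[\upshape(i)]
\item If $I(L_j)=\{i : a<i<b\}$ is not empty, with $a$ and $b$ as above,
then an end of $L_j$ lies in one of $B_a,\dotsc,B_b$.
\item For $1\leq i\leq m$, one of $y_0,\dotsc,y_m$ lies in
$B_{i-1}\cup B_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
At the start, the joints belong to no $T_i$. We repeatedly add a joint
$y_j$ to some $T_i$. Such a move is \emph{legal} if $y_j$ is free at $i$
and not in $T_{i-1}\cup T_{i+1}$, and neither $y_{j-1}$ nor $y_{j+1}$ is
in $T_i$. We make only legal moves.

We first achieve (i). Call a line $L_j$ \emph{deficient} as long as it
violates (i). In this case $w_a$ and $w_b$ are inner points. The ends of
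$L_j$ are then free at every $i\in I(L_j)$, and they belong to no $T_i$.
Put
\[
(y,y')=(y_j,y_{j+1})\ \text{ if } j\leq m-2,\qquad
(y,y')=(y_{j-1},y_{j-2})\ \text{ if } j\geq m-1 .
\]
Both $y$ and $y'$ are joints, as $m\geq4$. For $i\in I(L_j)$, adding $y$ to
$T_i$ is legal unless $y'\in T_i$. After this move, neither of the two
lines of the bridge through $y$ is deficient. So in this phase each joint
is added to at most one $T_i$, and a legal move is available whenever
$|I(L_j)|\geq2$.

We therefore begin with the deficient lines for which $I(L_j)$ has one
element. Suppose that $I(L_j)=\{i\}$ and that the move is not legal. Then
$y'$ was added to $T_i$ on behalf of another deficient line $L_k$, with
$I(L_k)=\{i\}$ and $|j-k|\leq2$. By symmetry we may assume $i\leq m/2$, so
that $i+1<m$. Then $d(q,L_j)=d(q,L_k)=i+1$. On each of the two lines, the
point nearest to $q$ is its point in $F_{i+1}$, which is an inner point.
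Join $q$ to these two inner points by geodesics, and join the inner points
to each other along the bridge, using at most three lines. Neither
geodesic uses $L_j$, so the resulting closed walk passes through $L_j$
exactly once, entering and leaving it at different points. Hence it
contains a circuit of length at most
\[
2\bigl(2(i+1)+3\bigr)\leq 2(m+5)<4n,
\]
which is impossible. This establishes (i), and further moves do not
destroy it.

Suppose now that (ii) fails for $i$. By symmetry we may assume $i<m$.
Adding $y_j$ to $T_i$, for $j\in\{1,2,3\}$, is legal unless
$y_j\in B_{i+1}$, and such a move repairs the failure. So assume that
$y_1,y_2,y_3$ all lie in $B_{i+1}$. If one of them were in $T_{i+1}$, its
neighbors on the bridge would be neither in $T_{i+1}$ nor in $F_{i+1}$. So
all three lie in $F_{i+1}$. By Lemma \ref{L:forced}(b), both $L_2$ and
$L_3$ are within distance $m-1$ of $x_{i+1}$. On the other hand
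$d'(x_{i+1},y_2)\geq m$, since $y_2\notin D_i$. Hence there are two
geodesics from $x_{i+1}$ to $y_2$, one through $L_2$ and one through
$L_3$. They give a circuit of length at most $4m<4n$ in $\Gamma'$, a
contradiction.
\end{proof}

\begin{proposition}\label{P:long}
Suppose that $m\geq2$ and $s\geq4$, or that $m\geq4$ and $s=3$. If
$\Gamma\in\Cl$ and $p,q$ is an open pair, then the coloring extends to
$\Gamma'$.
\end{proposition}
\begin{proof}
We first define the sets $T_i$. Initial points belong to none of them. Go
through the bridges of $\Gamma$ in the order of their creation. When we
reach a bridge, the two points which it connects have already been dealt
with. If $s\geq4$, its joints are put into no $T_i$. If $s=3$, we treat
them by Lemma \ref{L:marks}. In either case no $T_i$ contains both ends of
a line $L$ of this bridge.

If $I(L)$ is empty, we put the inner points of $L$ into no $T_i$.
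Otherwise we construct the sequence \eqref{E:walk}. An end of $L$ can lie
in $T_i$ only if $i\in I(L)$, and we then take this end as $w_i$. By (T1),
consecutive terms among those defined so far differ. We fill the remaining
places with inner points. If $s\geq4$, there are at least three inner
points, so we can fill the places one at a time, avoiding both neighboring
terms. If $s=3$, Lemma \ref{L:marks}(i) shows that each maximal run of
empty places is adjacent to at most one term which is an inner point. We
then let the two inner points alternate along the run, starting from that
side. An inner point of $L$ is put into $T_i$ exactly when $i\in I(L)$ and
it equals $w_i$.

In the end (T1) and (T2) hold, and therefore so do (B1)--(B3).

It remains to define $c_i\colon R_i\to Z_i$ for a given $i$. Choose the
values on initial points arbitrarily, and go through the bridges of
$\Gamma$ again. For a bridge with ends of lines $y_0,\dotsc,y_m$, we first
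define $c_i$ on the joints in $R_i$ so that $c_i(y_{j-1})\neq c_i(y_j)$
whenever both points lie in $R_i$. If $s\geq4$, this can be done one joint
at a time, since $|Z_i|\geq3$. If $s=3$, not all of $y_0,\dotsc,y_m$ lie in
$R_i$, by Lemma \ref{L:marks}(ii). So each maximal run of consecutive $y_j$
in $R_i$ contains at most one of $y_0$ and $y_m$, and we can alternate the
two values along it. Each line of the bridge has at most $s-1=|Z_i|$
points in $R_i$, by Lemma \ref{L:count}. Hence we can extend $c_i$ to its
inner points in $R_i$, keeping it injective on the line.

Now apply Lemma \ref{L:extend}.
\end{proof}

\section{Rich geometries}\label{S:rich}

We call a non-empty colored geometry \emph{rich} if it has no open pairs
and each of its points lies on infinitely many lines. In a rich geometry,
a pair $x,y$ is black if and only if $d(x,y)\leq m$.

\begin{lemma}\label{L:polygon}
A rich geometry is a thick generalized $2n$-gon.
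\end{lemma}
\begin{proof}
By (C2), a point $x$ and a line $L$ with $d(x,L)\geq m$ have a black pair
$x,y$ with $y\in L$, and then $d(x,y)\leq m$. So in the incidence graph
every point is within distance $2n-1$ of every line. All valencies are at
least $3$, and in particular the diameter is at most $2n$.

Take a walk of length $2n+1$ without backtracking. As there are no
circuits of length less than $4n$, its first $2n$ edges form a geodesic.
So the diameter is exactly $2n$. The endpoints of the whole walk are a
point and a line, and they are also joined by a path of length at most
$2n-1$. Hence the girth is exactly $4n$.
\end{proof}

\begin{theorem}\label{T:rich}
If $n$ and $s$ are as in the Main Theorem, then $\Gamma_0$ extends to a
countable rich geometry.
\end{theorem}
\begin{proof}
By Propositions \ref{P:quadrangle} and \ref{P:long}, we can bridge any open
pair of a member $\Gamma$ of $\Cl$ and remain in $\Cl$. For $n=2$ it is
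understood that a labeling is carried along. This allows us to perform two
kinds of tasks.

First, given a black pair, we can make its distance at most $m$: if it is
still open, we bridge it.

Second, given a point $x$, we can add a new line through $x$. As $\Gamma$
has finitely many lines, there is a $k$ such that $a_k$ and $b_k$ differ
from $x$ and lie on no line. Bridge the open pair $a_k,b_k$, and let $L$ be
one of the new lines. Then $d(x,L)=\infty$. By (C2), the point $x$ has a
black partner on $L$. The two form an open pair, which we bridge.

Each geometry involved is countable. So we can build a chain
$\Gamma_0\subset\Gamma_1\subset\dotsb$ in $\Cl$ in which the first task is
performed for every black pair that ever appears, and the second
infinitely often for every point. Let $M$ be its union. Every circuit and
every path of $M$ lies in some $\Gamma_j$, so $M$ is admissible and
satisfies (C1). If $d(x,L)\geq m$ in $M$, the same holds in every
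$\Gamma_j$ containing $x$ and $L$, which gives (C2). By construction $M$ is
rich.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Let $M$ be given by Theorem \ref{T:rich}. By Lemma \ref{L:polygon}, it is a
generalized $2n$-gon of order $(s,\aleph_0)$.

Let $T$ be the complete theory of $M$ as an incidence structure. Every
model of $T$ is a thick generalized $2n$-gon with $s+1$ points on each line
and infinitely many lines through each point. It therefore has an order
$(s,t)$ with $t$ infinite, and since its diameter is finite, its
cardinality is $t$. By the L\"owenheim--Skolem theorem, every infinite $t$
occurs.

In $M$ we have $d(a_j,b_k)\leq m$ if and only if $j\leq k$, so $T$ is
unstable. By Shelah's theorem \cite[Chapter VIII]{Sh90}, a countable
unstable theory has $2^t$ pairwise non-isomorphic models in each
uncountable cardinality $t$.
\end{proof}

\begin{remark}
Among finitely many lines of $M$, the one created last meets the others
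only in its two ends. Hence $M$ has no finite thick subpolygon, in
agreement with the results of \cite{BD16,BD17}.
\end{remark}

\begin{remark}
Together with \cite{Ca81,Br91,Ch05}, the Main Theorem decides the
existence of a semifinite quadrangle of order $(s,t)$ for all $s$ other
than $5,6,7,8$. We do not settle these four values. Nor do we settle $s=3$
for hexagons and octagons, or $s=2$ for $n\geq3$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Ba94} J. T. Baldwin, \emph{An almost strongly minimal
non-Desarguesian projective plane}, Trans. Amer. Math. Soc. {\bf 342},
695--711, (1994).

\bibitem{BMZ06} A. Baudisch, A. Martin-Pizarro, M. Ziegler, \emph{On fields
and colors}, arXiv:math/0605412, (2006).

\bibitem{BD16} A. Bishnoi, B. De Bruyn, \emph{On semi-finite hexagons of
order $(2,t)$ containing a subhexagon}, Ann. Comb. {\bf 20}, 433--452,
(2016).

\bibitem{BD17} A. Bishnoi, B. De Bruyn, \emph{On generalized hexagons of
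order $(3,t)$ and $(4,t)$ containing a subhexagon}, European J. Combin.
{\bf 62}, 115--123, (2017).

\bibitem{Br91} A. E. Brouwer, \emph{A non-degenerate generalized quadrangle
with lines of size four is finite}, in: Advances in Finite Geometries and
Designs, Oxford Univ. Press, 47--49, (1991).

\bibitem{Ca81} P. J. Cameron, \emph{Orbits of permutation groups on
unordered sets, II}, J. London Math. Soc. (2) {\bf 23}, 249--264, (1981).

\bibitem{Ch05} G. Cherlin, \emph{Locally finite generalized quadrangles
with at most five points per line}, Discrete Math. {\bf 291}, 73--79,
(2005).

\bibitem{Hr93} E. Hrushovski, \emph{A new strongly minimal set}, Ann. Pure
Appl. Logic {\bf 62}, 147--166, (1993).

\bibitem{Po99} B. Poizat, \emph{Le carr\'e de l'\'egalit\'e}, J. Symb.
Logic {\bf 64}, 1339--1355, (1999).

\bibitem{Sh90} S. Shelah, \emph{Classification Theory and the Number of
Nonisomorphic Models}, second edition, North-Holland, (1990).

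\bibitem{Te00} K. Tent, \emph{Very homogeneous generalized $n$-gons of
finite Morley rank}, J. London Math. Soc. (2) {\bf 62}, 1--15, (2000).

\bibitem{Ti59} J. Tits, \emph{Sur la trialit\'e et certains groupes qui
s'en d\'eduisent}, Publ. Math. IH\'ES {\bf 2}, 13--60, (1959).

\bibitem{Ti77} J. Tits, \emph{Endliche Spiegelungsgruppen, die als
Weylgruppen auftreten}, Invent. Math. {\bf 43}, 283--295, (1977).

\bibitem{VM98} H. Van Maldeghem, \emph{Generalized Polygons}, Monographs in
Mathematics {\bf 93}, Birkh\"auser, (1998).

\end{thebibliography}

\end{document}
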